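\documentclass[12pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{times}

\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}

\theoremstyle{remark}
\newtheorem*{notat}{Notations and Conventions}

\renewcommand{\labelenumi}{(\alph{enumi})}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\lann}{l.ann}
\DeclareMathOperator{\rann}{r.ann}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\GK}{GKdim}

\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\Dr}{D_r}
\newcommand{\Dl}{D_\ell}

\begin{document}

\title[Twisted Calabi-Yau algebras]{On primeness of noetherian twisted Calabi-Yau algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $R$ be a noetherian twisted Calabi-Yau algebra over a field. We prove that
$R$ is a finite direct product of prime rings, and that these are maximal orders
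if and only if the Nakayama bimodule of $R$ commutes with every reflexive prime
ideal. No grading, growth condition or polynomial identity is assumed. The
decomposition into prime rings is also obtained for all Auslander-regular
Cohen-Macaulay algebras.
\end{abstract}

\maketitle

\section*{Introduction}

An algebra $R$ over a field $k$ is called \emph{twisted Calabi-Yau} of dimension
$d$ if it has a finite resolution by finitely generated projective modules over
$R^e = R \otimes R^{\mathrm{op}}$, the groups $\Ext^i_{R^e}(R,R^e)$ vanish for
$i \neq d$, and
$$
U = \Ext^d_{R^e}(R,R^e)
$$
is an invertible $R$-bimodule. One calls $U$ the \emph{Nakayama bimodule}, and
$R$ is \emph{Calabi-Yau} if $U \simeq R$; see \cite{ginzburg}, \cite{RR1},
\cite{vdb}. These algebras have finite global dimension. They include the
coordinate rings of smooth affine varieties, enveloping algebras of
finite-dimensional Lie algebras, quantum groups \cite{BZ}, and many algebras
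defined by quivers with potential.

A commutative noetherian ring of finite global dimension is a direct product of
integrally closed domains. The noncommutative counterpart of such a domain is a
prime ring that is a maximal order. Triangular matrices show that finite global
dimension alone does not even make a noetherian ring semiprime, and it is an old
problem whether a suitable duality hypothesis restores the commutative picture.
The problem goes back to the work of Artin, Tate and Van den Bergh \cite{ATV} on
connected graded algebras. Reyes and Rogalski \cite{RR1}, \cite{RR2} have begun
to extend that theory to graded twisted Calabi-Yau algebras with idempotents.
Here we solve the problem for all noetherian twisted Calabi-Yau algebras, graded
or not.

\begin{thm}
Let $R$ be a noetherian twisted Calabi-Yau algebra over a field, with Nakayama
bimodule $U$. Then:
\begin{enumerate}
\item $R$ is a finite direct product of prime rings, and the center of each
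	factor is a completely integrally closed domain.
\item All factors are maximal orders if and only if $PU = UP$ for every prime
	ideal $P$ of $R$ that is reflexive as a right $R$-module. In particular,
	they are maximal orders if $R$ is Calabi-Yau.
\end{enumerate}
\end{thm}

It follows that a noetherian graded twisted Calabi-Yau algebra with a connected
quiver is prime, and that an indecomposable noetherian Calabi-Yau algebra
satisfies $R \simeq \End_{eRe}(Re)$ for every idempotent $e \neq 0$; see
\ref{SS:quiver} and \ref{SS:corner}.

The closest earlier results concern rings with a polynomial identity. Brown and
Hajarnavis \cite{BH} and Stafford and Zhang \cite{SZ} have shown that
homologically homogeneous rings that are integral over their centers, or PI, are
products of prime rings. Beyond this setting, one has \cite{ATV} for connected
graded algebras of dimension at most $4$, and a group of theorems that assume
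the Auslander condition. Under that condition, connected graded regular algebras
are domains (Levasseur \cite{levasseur}), and regular Cohen-Macaulay algebras
are semiprime \cite{levasseur}, \cite{ASZ}. The latter are maximal orders if, in
addition, their projective modules are stably free (Stafford \cite{stafford}).

Our proofs are modeled on two commutative arguments, Bass's characterization of
Gorenstein rings \cite{bass} and Serre's criterion for normality. Localization
at a prime ideal is not available, and we replace it by certain cohomological
functors, called \emph{probes} below. Their construction, in
Section~\ref{S:probes}, rests on the fact that the left and right duals of a
bimodule agree up to a twist by $U$. This is a form of Van den Bergh's duality
\cite{vdb}; for another recent use of the twisted Calabi-Yau property in the
study of bimodules, see \cite{LT}. The main obstacle is that, in the absence of
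a symmetric dimension function, a bimodule might be torsion on one side and
torsion-free on the other. This difficulty is familiar from the localization of
dualizing complexes \cite{YZ}, \cite{YZ2}, where it is met by extra hypotheses.
We avoid it by passing from a given prime to one that is maximal among the
primes bonded to it; see Section~\ref{S:bonds}.

Part (a) is proved in Section~\ref{S:parta}, using nothing but finite global
dimension and the existence of enough probes. In \ref{SS:auslander}, this yields
the same conclusion for Auslander-regular Cohen-Macaulay algebras. Part (b),
proved in Section~\ref{S:partb}, comes from an Euler characteristic on $G_0(R)$
that is nonnegative on bimodules and would be negative on $T/R$ for any
overorder $T \neq R$. We do not know whether the algebras in the Theorem always
satisfy the Auslander condition.

\begin{notat}
All rings are algebras over the field $k$, which acts centrally on bimodules,
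and $\otimes$ means $\otimes_k$. Modules are right modules unless we say
otherwise. For rings and bimodules, \emph{noetherian} means noetherian on both
sides. If $P$ is a prime ideal of a noetherian ring $R$, then $Q_P$ is the
simple artinian quotient ring of $R/P$, and we write $Q_i$ for $Q_{P_i}$. We use
without comment that $Q_P$ is flat over $R/P$, that $Q_P$-modules are injective
over $R/P$, and that finitely generated torsion-free $R/P$-modules embed in free
modules; see \cite{GW}.
\end{notat}

\section{Bonds and their duals} \label{S:bonds}

\noindent \emph{In this section $R$ is a noetherian algebra. From \ref{SS:duals}
on, it is twisted Calabi-Yau of dimension $d$, with Nakayama bimodule $U$.}

\subsection{Bonds} \label{SS:bonds}
Let $P$ be a prime ideal, and let $B$ be a bimodule that is finitely generated
on the left and satisfies $BP = 0$. Then
\begin{equation} \label{E:torsion}
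B \otimes_R Q_P = 0 \iff \rann B \neq P \ .
\end{equation}
Indeed, if $B$ is torsion over $R/P$, then one regular element of $R/P$ kills a
finite set of left generators, and so it kills $B$. Conversely, every nonzero
ideal of $R/P$ contains a regular element. The same holds with sides reversed.

Let $P_1$ and $P_2$ be prime ideals. Following Jategaonkar \cite{jategaonkar},
we call a nonzero noetherian bimodule $X$ a \emph{$(P_1,P_2)$-bond} if
$P_1X = XP_2 = 0$ and $X$ is torsion-free both as a left $R/P_1$-module and as a
right $R/P_2$-module. A nonzero subbimodule of a $(P_1,P_2)$-bond is again one.
The following facts are standard.

\begin{lem}
\begin{enumerate}
\item Every nonzero noetherian bimodule contains a bond, and hence has a finite
	filtration whose factors are bonds.
\item If $X$ is a $(P_1,P_2)$-bond, then the canonical maps from
	$Q_1 \otimes_R X$ and $X \otimes_R Q_2$ to
	$\wh{X} := Q_1 \otimes_R X \otimes_R Q_2$ are bijective.
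\item If there are a $(P_1,P_2)$-bond and a $(P_2,P_3)$-bond, then there is a
	$(P_1,P_3)$-bond.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose a nonzero subbimodule whose right annihilator $P_2$ is as large as
possible. Then $P_2$ is prime. The torsion submodule over $R/P_2$ is a
subbimodule, so it vanishes by \eqref{E:torsion}. Now repeat the argument on the
left, inside the chosen subbimodule.

(b) A regular element of $R/P_1$ acts injectively on $X$, hence on the
$Q_2$-module $X \otimes_R Q_2$. The latter has finite length, so the action is
bijective. Thus $X \otimes_R Q_2$ is already a left $Q_1$-module. The other map
is treated symmetrically.

(c) Call the bonds $X$ and $Y$. The nonzero $Q_1$-$Q_3$-bimodule
$\wh{X} \otimes_{Q_2} \wh{Y}$ is generated by the image of the noetherian
bimodule $X \otimes_R Y$. This image is a $(P_1,P_3)$-bond.
\end{proof}

\subsection{Left and right duals} \label{SS:duals}
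For a bimodule $B$, put
$$
\Dr^i(B) = \Ext^i(B_R,R_R) \qquad\text{and}\qquad
\Dl^i(B) = \Ext^i({}_RB,{}_RR) \ .
$$
Both are bimodules. The right action on $\Dr^i(B)$, and more generally on
$\Ext^i_R(B,M)$ for any module $M$, comes from the left action on $B$. Likewise,
the left action on $\Dl^i(B)$ comes from the right action on $B$. In particular,
$\lann B \subseteq \rann \Dr^i(B)$ and $\rann B \subseteq \lann \Dl^i(B)$.

Since $U$ is invertible, the rule
$$
\nu(J)U = UJ
$$
defines an automorphism $\nu$ of the lattice of ideals of $R$. It respects
products, and so it permutes the prime ideals.

\begin{lem}
Let $B$ be a noetherian bimodule.
\begin{enumerate}
\item $\Dr^i(B) \otimes_R U \simeq U \otimes_R \Dl^i(B)$ as bimodules.
\item $\Dr^i(B)$ and $\Dl^i(B)$ are noetherian bimodules, and
	$$
	\lann \Dr^i(B) = \nu\bigl(\lann \Dl^i(B)\bigr), \qquad
	\rann \Dr^i(B) = \nu\bigl(\rann \Dl^i(B)\bigr) \ .
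	$$
\item If $M$ is a finitely generated module, then so is $\Ext^i_R(B,M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) We show that both sides are isomorphic to
$\Ext^{i+d}_{R^e}(B,R \otimes R)$. As usual, $\Ext$ is formed with respect to
the outer actions on $R \otimes R$, and the inner actions make it a bimodule.

Let $C \to R$ be a finite resolution by finitely generated projective bimodules,
and let $R \to I$ be a resolution by injective bimodules. The terms of $I$ are
injective as right modules. As $R$ is noetherian, the same is true of the terms
of $R \otimes I$. The complex $C \otimes_R B$ resolves $B$ by summands of sums
of copies of $R \otimes B$, and
$\Ext^j_{R^e}(R \otimes B,\,.\,) \simeq \Ext^j_R(B,\,.\,)$. Therefore
$\Ext^*_{R^e}(B,R \otimes R)$ is the cohomology of
$$
\Hom_{R^e}(C \otimes_R B, R \otimes I) \simeq \Hom_{R^e}(C, R \otimes N)
\simeq N \otimes_R \Hom_{R^e}(C,R \otimes R) \ ,
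$$
where $N = \Hom_R(B,I)$. The first isomorphism holds because $B_R$ is finitely
generated, and the second because the terms of $C$ are finitely generated
projective. Both respect the inner actions. Now $\Hom_{R^e}(C,R \otimes R)$ is a
bounded complex of projective left modules whose only cohomology is the
projective left module $U$, in degree $d$. So the cohomology of the displayed
complex in degree $i+d$ is $H^i(N) \otimes_R U = \Dr^i(B) \otimes_R U$.
Reversing sides, we obtain $U \otimes_R \Dl^i(B)$ instead.

(b) $\Dr^i(B)$ is finitely generated on the left and $\Dl^i(B)$ on the right.
Tensoring with an invertible bimodule preserves either property, so (a) shows
that both duals are noetherian. For the formulas, compare annihilators in (a).

(c) For projective $M$ this follows from (b). In general, use induction on the
projective dimension of $M$.
\end{proof}

\subsection{Extremal primes} \label{SS:extremal}
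Write $P_1 \sim P_2$ if there is a $(P_1,P_2)$-bond.

\begin{lem}
If $X$ is a $(P,P_0)$-bond and $M$ is a $(P_1,P_0)$-bond, then
$H = \Hom_R(X,M)$ is a $(P_1,P)$-bond, with
$\wh{H} \simeq \Hom_{Q_0}(\wh{X},\wh{M})$. The relation $\sim$ is an equivalence
relation, and $\nu(P) \sim P$ for all primes $P$.
\end{lem}

\begin{proof}
As a left module, $H$ embeds in some $M^n$. Together with
Lemma~\ref{SS:duals}(c), this shows that $H$ is noetherian. Since $X_R$ is
finitely presented,
$$
Q_1 \otimes_R H \simeq \Hom_R(X, Q_1 \otimes_R M) =
\Hom_{Q_0}(\wh{X},\wh{M}) \ .
$$
The last term is a nonzero $Q_1$-$Q_P$-bimodule, and $H$ embeds in it. This
proves the first assertion. The case $M = R/P_0$ shows that $\sim$ is symmetric.
It is clearly reflexive, and it is transitive by Lemma~\ref{SS:bonds}(c).
Finally, $U/UP$ is a $(\nu(P),P)$-bond.
\end{proof}

Call a prime ideal \emph{extremal} if it is maximal, under inclusion, in its
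equivalence class. Every class has such a member, because $R$ is noetherian.

\begin{cor}
Let $P$ be extremal and $P' \sim P$. If $L$ is a noetherian bimodule with
$PL = LP' = 0$, then $L \otimes_R Q_{P'}$ is a left $Q_P$-module.
\end{cor}

\begin{proof}
Since $L \otimes_R Q_{P'}$ has finite length over $Q_{P'}$, it is enough to show
that it is torsion-free as a left $R/P$-module. Otherwise its left torsion
submodule meets the image of $L$ in a nonzero noetherian bimodule. This bimodule
contains a $(P_1,P_2)$-bond. Here $P_2 = P'$, because the bond lies in a right
$Q_{P'}$-module, and $P_1 \supsetneq P$, by the left-handed version of
\eqref{E:torsion}. But $P_1 \sim P' \sim P$, which contradicts the choice of $P$.
\end{proof}

\section{Probes} \label{S:probes}

\noindent \emph{In this section $R$ is a noetherian algebra of finite global
dimension. From \ref{SS:construction} on, it is twisted Calabi-Yau.}

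\subsection{Definition} \label{SS:probes}
Let $F = (F^i)_{i \ge 0}$ be a cohomological $\delta$-functor from finitely
generated $R$-modules to modules over some ring $\Lambda$. If $B$ is a
noetherian bimodule, then left multiplications make each $F^i(B)$ an
$R$-$\Lambda$-bimodule. We call $F$ a \emph{probe of degree $c$} if
$F^i(R) = 0$ for $i \neq c$ and
$$
W = F^c(R)
$$
is a simple $R$-$\Lambda$-bimodule. The letter $W$ will always have this meaning
when a probe is under discussion. For any ideal $J$, the subbimodule $JW$ is $0$
or $W$; so $\lann W$ is prime. We say that $F$ \emph{detects} $B$ if
$F^0(B) \neq 0$.

\begin{lem}
If $F$ is a probe of degree $c$, then $F^i = 0$ for $i > c$, and there is a
natural isomorphism $M \otimes_R W \simeq F^c(M)$.
\end{lem}

\begin{proof}
The vanishing of $F^i(M)$ for all $i > c$ follows by induction on the projective
dimension of $M$. Hence $F^c$ is right exact. The natural map
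$M \otimes_R F^c(R) \to F^c(M)$ is bijective for free $M$ of finite rank, and
therefore for all finitely generated $M$.
\end{proof}

\subsection{The probe of a minimal bond} \label{SS:construction}
Let $P_0$ be any prime ideal. Choose an extremal prime $P \sim P_0$, and a
$(P,P_0)$-bond $X$ for which the left $Q_P$-module $\wh{X}$ has the least
possible length. Then $\wh{X}$ is simple as a $Q_P$-$R$-bimodule, since every
nonzero subbimodule is generated over $Q_P$ by its intersection with $X$, which
is a bond. The modules $\Ext^i_R(X,M)$ are annihilated by $P$. Hence
$$
F^i(M) = \Ext^i_R(X,M) \otimes_R Q_P
$$
is a $\delta$-functor. Its values are $Q_P$-modules of finite length, by
Lemma~\ref{SS:duals}(c).

\begin{prop}
$F$ is a probe, and $\lann W = \nu(P_0)$.
\end{prop}

\begin{proof}
Put $S = R/P$, $P' = \nu^{-1}(P)$ and $L^i = \Dl^i(S)$. Then $PL^i = L^iP' = 0$,
by Lemma~\ref{SS:duals}(b). By Corollary~\ref{SS:extremal},
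$L^i \otimes_R Q_{P'}$ is a left $Q_P$-module, hence an injective left
$S$-module.

Let $Y$ be any noetherian bimodule with $PY = 0$, and consider the change of
rings spectral sequence for the left module $Y$,
$$
\Ext^a_S(Y,L^b) \Longrightarrow \Dl^{a+b}(Y) \ .
$$
Its terms and its abutment are annihilated by $P'$ on the right, so we may
tensor it with $Q_{P'}$. Since ${}_SY$ has a resolution by finitely generated
projectives, the terms become $\Ext^a_S(Y, L^b \otimes_R Q_{P'})$, and these
vanish for $a > 0$. The edge maps thus give bimodule isomorphisms
\begin{equation} \label{E:generic}
\Dl^i(Y) \otimes_R Q_{P'} \simeq
\Hom_{Q_P}(Q_P \otimes_R Y,\ L^i \otimes_R Q_{P'}) \ .
\end{equation}
By \eqref{E:torsion} and Lemma~\ref{SS:duals}(b), the left side vanishes exactly
if $\Dr^i(Y) \otimes_R Q_P$ does. With
$\Sigma = \{ i \mid L^i \otimes_R Q_{P'} \neq 0 \}$, we therefore have
\begin{equation} \label{E:right}
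\Dr^i(Y) \otimes_R Q_P \neq 0 \iff Q_P \otimes_R Y \neq 0 \text{ and }
i \in \Sigma \ .
\end{equation}
The algebra $R^{\mathrm{op}}$ is twisted Calabi-Yau as well, and $P$ remains
extremal for it, since $\sim$ is symmetric. So there is a finite set $\Sigma'$
such that, for every noetherian bimodule $Z$ with $ZP = 0$,
\begin{equation} \label{E:left}
Q_P \otimes_R \Dl^j(Z) \neq 0 \iff Z \otimes_R Q_P \neq 0 \text{ and }
j \in \Sigma' \ .
\end{equation}

Next, consider the biduality spectral sequence of the module $X_R$; see
\cite[\S 2]{levasseur}. It has
$$
E_2^{j,-i} = \Dl^j\bigl(\Dr^i(X)\bigr) \ ,
$$
and its abutment is $X$ for $j = i$ and zero in all other total degrees. Being
natural in $X_R$, it is a spectral sequence of $S$-$R$-bimodules. Tensor it with
$Q_P$ on the left. By \eqref{E:right} and \eqref{E:left}, the nonzero
$E_2$-terms are now exactly those with $(j,i) \in \Sigma' \times \Sigma$. This
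set is nonempty, because $\wh{X} \neq 0$. Every differential strictly increases
both $j$ and $i$, so the terms at the corners $(\max \Sigma', \min \Sigma)$ and
$(\min \Sigma', \max \Sigma)$ survive. It follows that
$$
\max \Sigma' = \min \Sigma \le \max \Sigma = \min \Sigma' \ .
$$
Hence $\Sigma = \Sigma' = \{c\}$ for some $c$. Thus $F^i(R) \neq 0$ precisely
for $i = c$. Moreover, with $Z = \Dr^c(X)$, we have $W = Z \otimes_R Q_P$ and
$$
Q_P \otimes_R \Dl^c(Z) \simeq \wh{X}
$$
as $Q_P$-$R$-bimodules.

Suppose that $W$ has a subbimodule other than $0$ and $W$, and let $Z_1$ be its
preimage in $Z$. Neither $Z_1$ nor $Z/Z_1$ is torsion over $S$. By
\eqref{E:left}, the long exact sequence of the functors $\Dl^j$ yields an exact
sequence of $Q_P$-$R$-bimodules
$$
0 \to Q_P \otimes_R \Dl^c(Z/Z_1) \to \wh{X} \to Q_P \otimes_R \Dl^c(Z_1) \to 0
$$
with nonzero end terms. This contradicts the simplicity of $\wh{X}$. So $F$ is a
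probe.

Finally, let $J$ be an ideal. Lemma~\ref{SS:duals}(a) gives
$\nu(J)Z \otimes_R U \simeq U \otimes_R J\Dl^c(X)$. Comparing right annihilators
and using \eqref{E:torsion}, we see that $\nu(J)W = 0$ if and only if $J$
annihilates $\Dl^c(X) \otimes_R Q_{P'}$. By \eqref{E:generic}, this happens if
and only if $\wh{X}J = 0$, that is, $J \subseteq P_0$.
\end{proof}

\subsection{Values on bonds} \label{SS:values}
Keep the notation of \ref{SS:construction}, and put
$V = \Hom_{Q_0}(\wh{X},Q_0)$. This is a nonzero $Q_0$-$Q_P$-bimodule.

\begin{lem}
Let $M$ be a $(P_1,P_2)$-bond. If $P_2 = P_0$, then
$F^0(M) \simeq \wh{M} \otimes_{Q_0} V \neq 0$ as $R$-$Q_P$-bimodules. If
$P_2 \neq P_0$, then $F^0(M) = 0$.
\end{lem}

\begin{proof}
The first assertion follows from Lemma~\ref{SS:extremal}. If
$P_0 \not\subseteq P_2$, then no nonzero element of $M$ is annihilated by $P_0$,
and so $\Hom_R(X,M) = 0$. Suppose that $P_0 \subsetneq P_2$. Then
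$Q_P \otimes_R (X/XP_2) = \wh{X}/\wh{X}P_2 = 0$, so a regular element of $R/P$
annihilates $X/XP_2$. Every homomorphism $X \to M$ factors through $X/XP_2$.
Hence $\Hom_R(X,M)$ is torsion over $R/P$.
\end{proof}

Since $P_0$ was arbitrary and $F^0$ is left exact, Lemma~\ref{SS:bonds}(a) now
shows that $R$ has the following property:
\begin{equation} \label{*}
\text{\emph{Every nonzero noetherian bimodule is detected by a probe.}} \tag{*}
\end{equation}

\section{Proof of the Theorem, part (\textnormal{a})} \label{S:parta}

\noindent \emph{In this section $R$ may be any noetherian algebra of finite
global dimension that satisfies} \eqref{*}.

\subsection{Nilpotent ideals} \label{SS:nilpotent}
Suppose that $N$ is a nonzero ideal with $N^2 = 0$, and let $F$ be a probe that
detects $N$. Then $F^0(N)$ is a nonzero subbimodule of $F^0(R)$. So $F$ has
degree $0$, and $F^0(N) \to W$ is bijective. As $N$ annihilates $N$, it
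annihilates $F^0(N)$; thus $NW = 0$. On the other hand, Lemma~\ref{SS:probes}
identifies our bijection with the multiplication map $N \otimes_R W \to W$,
whose image is $NW$. This is absurd.

Therefore $R$ is semiprime. From now on, $Q$ denotes its semisimple quotient
ring.

\subsection{Finite overrings} \label{SS:overrings}
By a \emph{finite overring} of $R$ we mean a ring $T$ with
$R \subseteq T \subseteq Q$ that is noetherian as an $R$-bimodule.

\begin{lem}
Let $T$ be a finite overring and $F$ a probe that detects $T/R$. Then $F$ has
degree $1$, $F^0(T/R) \simeq W$, and $T \otimes_R W = 0$.
\end{lem}

\begin{proof}
Put $B = T/R$ and $J = \rann B$. There are regular elements $x,y \in R$ with
$xT \subseteq R$ and $Ty \subseteq R$. Suppose that $F$ has degree $0$. Then
$y \in J$ acts injectively on $W = F^0(R)$. So $JW = W$, which gives
$F^0(B) \simeq B \otimes_R JW = 0$, contrary to our assumption.

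Hence $F^0(R) = 0$. Since $T_R \simeq xT$ embeds in $R$, we also have
$F^0(T) = 0$. So there is an exact sequence of bimodules
$$
0 \to F^0(B) \to F^1(R) \to F^1(T) \ .
$$
It shows that $F$ has degree $1$. As $W$ is simple, the first map is bijective
and the second is zero. By Lemma~\ref{SS:probes}, the second map is
$W \to T \otimes_R W$, $w \mapsto 1 \otimes w$. Its image generates
$T \otimes_R W$ as a left $T$-module, whence $T \otimes_R W = 0$.
\end{proof}

\subsection{Central elements} \label{SS:central}
We claim:
\begin{quote}
\emph{If $z$ is central in $Q$ and there is a regular element $x \in R$ with
$z^nx \in R$ for all $n \ge 0$, then $z \in R$.}
\end{quote}
The ring $T = R[z]$ lies in $Rx^{-1}$. So it is generated as an $R$-module, on
either side, by finitely many powers of $z$. Suppose that $T \neq R$. Choose a
probe that detects $T/R$, and put $P = \lann W$. We use the lying over theorem
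of Robson and Small \cite{RS}, cf.~\cite[\S 10.2]{MR}: if a ring $T$ is
generated as a module over a subring $R$ by finitely many elements that
centralize $R$, then every prime ideal of $R$ is the contraction of a prime
ideal of $T$. Thus $T$ has an ideal $I$ with $I \cap R = P$. The finitely
generated $R/P$-module $T/I$ contains $R/P$, so it is not torsion. Consequently,
there is a nonzero module map $f \colon T \to R/P$. The induced map
$$
T \otimes_R W \to R/P \otimes_R W = W
$$
has image $f(T)W$, which is nonzero because $W$ is faithful over $R/P$. This
contradicts Lemma~\ref{SS:overrings} and proves the claim.

The claim applies to every central idempotent of $Q$. Hence $R$ is a direct
product of orders in the simple components of $Q$, and these orders are prime
rings. It also applies to every element of the fraction field of the center of a
factor that is almost integral over that center. This establishes part (a).

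\section{Proof of the Theorem, part (\textnormal{b})} \label{S:partb}

Now $R$ is again a noetherian twisted Calabi-Yau algebra. Call an ideal $I$
\emph{regular} if it contains a regular element, and put
$$
O_\ell(I) = \{ q \in Q \mid qI \subseteq I \}, \qquad
O_r(I) = \{ q \in Q \mid Iq \subseteq I \} \ .
$$
The prime factors of $R$ are all maximal orders if and only if
$O_\ell(I) = O_r(I) = R$ for every regular ideal $I$; see
\cite[Proposition 5.1.4]{MR}. Note also that $PU = UP$ means $\nu(P) = P$.

\subsection{Reflexive ideals} \label{SS:reflexive}
For a regular ideal $I$, we identify $\Hom_R(I,R)$ with
$I^* = \{ q \in Q \mid qI \subseteq R \}$. The module $Q$ is injective and
$\Hom_R(R/I,Q) = 0$. So
$$
I^*/R \simeq \Hom_R(R/I,Q/R) \simeq \Dr^1(R/I) \ .
$$
By Lemma~\ref{SS:duals}(b), $I^*$ is a noetherian bimodule and
\begin{equation} \label{E:star}
\nu(I)\,I^* \subseteq R \ .
\end{equation}
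In particular, $O_\ell(I) \subseteq I^*$ is a finite overring of $R$, and so is
$O_r(I)$, by symmetry. The double dual of $I$ is
$\{ q \in Q \mid I^*q \subseteq R \}$. Hence $I$ is reflexive if and only if
$I = \rann(I^*/R)$.

A prime ideal $P$ that is not regular is minimal. By part (a), it has the form
$(1-e)R$ for a central idempotent $e$. Then $\Dr^0(R/P)$ and $\Dl^0(R/P)$ are
both isomorphic to $eR$, and Lemma~\ref{SS:duals}(b) gives $\nu(P) = P$.

\subsection{Necessity} \label{SS:necessity}
Let $P$ be a reflexive prime with $\nu(P) \neq P$. By \ref{SS:reflexive}, $P$ is
regular and $P^* \neq R$. Furthermore $\nu(P) \not\subseteq P$, since otherwise
the ideals $\nu^{-n}(P)$ would form a strictly ascending chain. By
\eqref{E:star}, the ideal $P^*P$ of $R$ satisfies
$\nu(P) \cdot P^*P \subseteq P$. Hence $P^*P \subseteq P$, and
$O_\ell(P) = P^* \neq R$.

\subsection{Sufficiency} \label{SS:sufficiency}
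Assume that $\nu$ fixes every reflexive prime. It suffices to show that $R$ has
no finite overring $T \neq R$. Suppose that there is one, and choose a
$(P_1,P_0)$-bond $B_0$ in $B = T/R$. The prime $P_0$ contains $\rann B$, so it
is regular. Since $B_0 \subseteq P_0^*/R$, we have $\rann(P_0^*/R) = P_0$. Thus
$P_0$ is reflexive, and $\nu(P_0) = P_0$.

Let $F$ and $V$ be attached to $P_0$ as in \ref{SS:construction} and
\ref{SS:values}. Then $F$ detects $B_0$, and hence $B$. By
Lemma~\ref{SS:overrings}, $F$ has degree $1$ and $F^0(B) \simeq W$. Since $W$ is
simple,
$$
W \simeq F^0(B_0) \simeq \wh{B}_0 \otimes_{Q_0} V \ .
$$
The last term is a nonzero left $Q_1$-module. So $P_1 = \lann W$, and
Proposition~\ref{SS:construction} gives $P_1 = \nu(P_0) = P_0$. Therefore
$\wh{B}_0$ is a nonzero $Q_0$-bimodule. Tensoring with it takes the simple
$Q_0$-module to a nonzero $Q_0$-module, and so it never decreases lengths.

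Since $F^i = 0$ for $i > 1$, we obtain a homomorphism
$\chi \colon G_0(R) \to \mathbb{Z}$ from the Grothendieck group of finitely
generated $R$-modules by setting
$$
\chi(M) = \length F^1(M) - \length F^0(M) \ .
$$
We claim that $\chi(M) \ge 0$ for every bond $M$. If $\rann M \neq P_0$, then
$F^0(M) = 0$, by Lemma~\ref{SS:values}. If $\rann M = P_0$, then
Lemmas~\ref{SS:values} and \ref{SS:probes} give
$$
F^0(M) \simeq \wh{M} \otimes_{Q_0} V, \qquad
F^1(M) \simeq M \otimes_R W \simeq
\bigl(\wh{M} \otimes_{Q_0} \wh{B}_0\bigr) \otimes_{Q_0} V \ .
$$
The $Q_0$-module in parentheses has a direct summand isomorphic to $\wh{M}$, and
the claim follows.

By Lemma~\ref{SS:bonds}(a), we conclude that $\chi(B) \ge 0$. However,
$F^0(B) \neq 0$, while $F^1(B) \simeq B \otimes_R W$ is an image of
$T \otimes_R W = 0$. So $\chi(B) < 0$. This contradiction finishes the proof of
the Theorem.

\section{Some comments and examples} \label{S:comments}

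\subsection{Quiver algebras} \label{SS:quiver}
Let $R$ be the quotient of the path algebra of a finite connected quiver, with
arrows of positive degrees, by a homogeneous ideal consisting of combinations of
paths of length at least $2$. A central idempotent of $R$ has degree $0$ and
commutes with all arrows, so it is $0$ or $1$. Part (a) of the Theorem therefore
gives, in every dimension:
\begin{quote}
If $R$ is noetherian and twisted Calabi-Yau, then $R$ is prime.
\end{quote}

\subsection{Corner rings} \label{SS:corner}
Amiot, Iyama and Reiten \cite[\S 2]{AIR} proved the following double centralizer
property for $d \ge 2$, under the assumption that $R/ReR$ is finite-dimensional.

\begin{cor}
Let $R$ be a noetherian Calabi-Yau algebra without nontrivial central
idempotents, and let $e \in R$ be any nonzero idempotent. Then the canonical map
$R \to \End_{eRe}(Re)$ is an isomorphism.
\end{cor}

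\begin{proof}
By the Theorem, $R$ is a prime maximal order. So $\lann Re = 0$, and the map is
injective. Given $f \in \End_{eRe}(Re)$, define an endomorphism of the right
module $I = ReR$ by
$$
\sum a_ieb_i \mapsto \sum f(a_ie)eb_i \ .
$$
This is well defined: if $\sum a_ieb_i = 0$, then
$\sum f(a_ie)eb_ire = f(\sum a_ieb_ire) = 0$ for all $r \in R$. Since $Q$ is
injective, the endomorphism is left multiplication by some $q \in Q$. Then
$q \in O_\ell(I) = R$, and $q$ induces $f$.
\end{proof}

\subsection{Auslander-regular algebras} \label{SS:auslander}
Let $R$ be a noetherian algebra of finite global dimension. The \emph{grade}
$j(M)$ of a finitely generated left or right module $M$ is the least $i$ with
$\Ext^i_R(M,R) \neq 0$. One calls $R$ \emph{Auslander-regular} if all submodules
of $\Ext^i_R(M,R)$ have grade at least $i$, for all $M$ and $i$. It is
\emph{Cohen-Macaulay} if $j(M) + \GK M = \GK R < \infty$ for all $M \neq 0$.

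\begin{prop}
Part \textnormal{(a)} of the Theorem holds for every Auslander-regular
Cohen-Macaulay algebra.
\end{prop}

\begin{proof}
By Section~\ref{S:parta}, we only have to verify \eqref{*}. For a prime $P$, put
$S = R/P$ and $F^i = \Ext^i_R(S,\,.\,) \otimes_R Q_P$. Then $F^0$ is nonzero on
every bond with right annihilator $P$. So it suffices to show that $F$ is a
probe. Put $c = j(S)$.

If $Y$ is an $R$-$S$-bimodule that is finitely generated on the left, then
$\GK(S/\rann Y) \le \GK({}_RY)$; see \cite[Lemma 5.3]{KL}. By \eqref{E:torsion},
$Y$ is therefore torsion over $S$ whenever $j({}_RY) > c$. This shows that
$F^i(R) = 0$ for $i \neq c$. Also $W = F^c(R) \neq 0$, since otherwise induction
on projective dimension would give $F = 0$.

Suppose that $W$ is not simple. Then $\Dr^c(S)$ has a subbimodule $Y$ such that
neither $Y$ nor $\Dr^c(S)/Y$ is torsion over $S$; so both have grade $c$ as left
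modules. Consider the category of finitely generated modules of grade at least
$c$, modulo those of grade greater than $c$. The functors $\Ext^c_R(\,.\,,R)$
give an exact duality between its left and right versions; see \cite[\S 1]{ASZ}
or \cite[\S 2]{YZ}. Under this duality, $Y$ yields a nonzero proper subobject of
$S$ that is stable under all left multiplications. The largest right ideal $I$
of $S$ representing this subobject is then a nonzero two-sided ideal with
$j(S/I) = c$. This is impossible, because $\GK(S/I) < \GK S$ by
\cite[Proposition 3.15]{KL}.
\end{proof}

\subsection{The role of the hypotheses} \label{SS:examples}

\subsubsection{The twist}
Assume that $k$ has characteristic $\neq 2$. Let $R$ be the skew group ring of
$k[x]$ by the group $\langle g \rangle$ of order $2$, acting by $x \mapsto -x$.
This is a prime twisted Calabi-Yau algebra of dimension $1$, and $\nu$ is induced
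by $x \mapsto x$, $g \mapsto -g$. The primes $(x,g-1)$ and $(x,g+1)$ are
projective, and $\nu$ interchanges them. Accordingly, $R$ is a hereditary order
that is not maximal. So the condition in part (b) can fail.

\subsubsection{Finite global dimension alone}
Let $R = k[x] \oplus N$, where $N = kn$ and $xn = 0$, $nx = n$, $n^2 = 0$. Left
multiplication by $x-1$ is injective on $R$, with cokernel isomorphic to $N$. So
$R/N = k[x]$ has projective dimension at most $2$, and $R$ is a noetherian
algebra of global dimension at most $3$. Its finitely generated projective
modules are free, since this holds modulo the nilpotent ideal $N$. Yet $R$ is
not semiprime. Thus a condition on projective modules cannot replace the duality
of \ref{SS:duals}.

\subsubsection{Local rings}
Ramras \cite{ramras} has asked whether a noetherian local ring of finite global
dimension must be a domain. By a theorem of Walker \cite{walker}, it would be
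enough to show that it is semiprime, and hence to verify \eqref{*}. Our
construction of probes does not reach that far. Indeed, the algebras of Rogalski
and Sierra \cite{RoSi} show that even a noetherian connected graded algebra of
finite global dimension need not be twisted Calabi-Yau.

\end{document}
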